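\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\A{\mathbb{A}}
\def\FF{\mathcal{F}}
\def\JJ{\mathcal{J}}
\def\KK{\mathcal{K}}
\def\PP{\mathcal{P}}
\def\QQ{\mathcal{Q}}
\DeclareMathOperator{\Kh}{Kh}
\DeclareMathOperator{\BN}{BN}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\HY}{HY}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}

\begin{abstract}
We compute the rational Khovanov homology of the torus knots $T(n,n+1)$ and the torus links $T(n,n)$ for every $n$. The answer for $T(n,n+1)$ confirms a conjecture of Shumakovitch and Turner. We bound the homology from above using cobordism maps between cables of the unknot, bound it from below using the link splitting deformation, and show that the two bounds agree. As a corollary, the integral Khovanov homology of these links has no $p$-torsion for any prime $p>n$. We also prove the presentation conjectured by Gorsky, Oblomkov, and Rasmussen for the homology of their Koszul model on infinitely many strands.
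\end{abstract}

\title{Link splitting and the Khovanov homology of the torus knots $T(n,n+1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction} \label{sec: intro}

Khovanov homology \cite{Khovanov} assigns to an oriented link $L$ and a field $\F$ a bigraded vector space $\Kh(L;\F)$, whose graded Euler characteristic is the Jones polynomial. We record it by its Poincar\'e polynomial
\[
P_\F(L)=\sum_{h,j} t^hq^j\dim \Kh^{h,j}(L;\F).
\]
The Jones polynomials of torus links have a short closed formula, but computing their Khovanov homology is a long-standing problem. The answer is known on two strands \cite{Khovanov} and on three \cite{Turner, Stosic2}, and there is recent work on four \cite{Kelomaki}. For an arbitrary number of strands, Sto\v{s}i\'c \cite{Stosic1, Stosic2} computed the lowest few homological degrees and, for certain links, the highest one. Ren \cite{Ren} found a vanishing region and determined the Lee filtration. In this paper we compute the whole homology for two families of unbounded braid index, in terms of the following polynomials.

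\begin{definition} \label{def: polys}
Set $a_0=1$ and $a_1=k_0=k_1=1+q^2$. For $n\ge2$, set
\begin{equation} \label{eq: recursion}
a_n=k_{n-1}+t^{2n-2}q^{2n}\,a_{n-2},\qquad k_n=a_n+t^{2n-1}q^{2n+4}\,a_{n-2}.
\end{equation}
\end{definition}

Our main result is as follows.

\begin{theorem} \label{thm: main}
Let $n\ge1$, and let $\F$ be a field whose characteristic is zero or greater than $n$. The positive torus links $T(n,n+1)$ and $T(n,n)$ satisfy
\begin{align*}
P_\F(T(n,n+1))&=q^{n^2-n-1}\,k_n,\\
P_\F(T(n,n))&=q^{n^2-2n}\sum_{0\le i\le n/2}\left(\binom ni-\binom n{i-1}\right)t^{2i(n-i)}q^{2i(n-i+2)}\,a_{n-2i}.
\end{align*}
\end{theorem}

Eliminating $a_n$ from \eqref{eq: recursion} gives
\begin{equation} \label{eq: ST}
k_n=k_{n-1}+t^{2n-2}q^{2n}\,k_{n-2}+t^{2n-1}q^{2n+4}\,k_{n-3}\qquad(n\ge3).
\end{equation}
Shumakovitch and Turner conjectured that the rational Khovanov homology of $T(n,n+1)$ obeys this recursion; their conjecture is recorded in \cite{GOR}. Theorem \ref{thm: main} proves it. For $T(n,n)$, Ren \cite{Ren} proposed a conjectural recursive formula. To our knowledge, neither family had been computed beyond the values of $n$ that a computer can reach. As an illustration, the theorem gives ranks $1,6,14,9$ for $\Kh^{16,j}(T(6,6);\Q)$ with $j=44,46,48,50$, in agreement with the table in \cite{Ren}.

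\subsection{Applications to torsion, rank, and width}

Since the answer does not depend on the field, it restricts the integral homology.

\begin{corollary} \label{cor: torsion}
The groups $\Kh(T(n,n+1);\Z)$ and $\Kh(T(n,n);\Z)$ have no $p$-torsion for any prime $p>n$.
\end{corollary}

Smaller primes do occur. For instance, $\Kh(T(6,7);\Z)$ has $2$-, $3$-, and $5$-torsion \cite{Ren}.

We can also read off the size of the homology. Recall that its \emph{width} is $1+(\delta_{\max}-\delta_{\min})/2$, where $\delta=j-2h$ ranges over the bidegrees in which the homology is nonzero.

\begin{corollary} \label{cor: size}
The dimensions of $\Kh(T(n,n+1);\Q)$ for $n=1,2,3,\dots$ form the sequence $2,4,8,14,26,48,\dots$, in which each term after the third is the sum of the preceding three. The width of $\Kh(T(n,n+1);\Q)$ is $\lfloor (n-1)^2/4\rfloor+2$.
\end{corollary}

\subsection{Link splitting and the Koszul model}

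Batson and Seed \cite{BatsonSeed} deformed the Khovanov complex by placing a weight on each component of a link. Changing a crossing between two components then induces an isomorphism, once the difference of their weights is inverted. Gujral and Levine \cite{GujralLevine} made this construction local, using curved complexes for tangles, and showed that cobordism maps commute with the crossing change maps. They could therefore compute a map after pulling the components apart, and then return to the undeformed theory. Our lower bound has a similar structure. We use the version of the deformation for Soergel bimodules, due to Gorsky and Hogancamp \cite{GH}, and the operations that we carry through the crossing changes are a product and a differential.

This leads to the differential graded algebra
\[
\KK=\Q[u_0,u_1,\dots]\otimes\Lambda[\xi_0,\xi_1,\dots],\qquad du_i=0,\quad d\xi_m=\sum_{i+j=m}u_iu_j.
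\]
Let $\KK_n$ be the subalgebra on the generators of index less than $n$. Gorsky, Oblomkov, and Rasmussen \cite{GOR} conjectured that $\KK_n$ computes the limit of $\Kh(T(n,m))$ as $m\to\infty$. Hogancamp \cite{Hogancamp} found a model for this limit on the same generators. Ballinger, Gorsky, Hogancamp, and Wang \cite{BGHW} then used link splitting to identify $H_*(\KK_n)$ with the $E_2$ page of a spectral sequence converging to the limit. That is an upper bound on Khovanov homology. To make it a lower bound, we need to know generators for the $E_2$ page as an algebra, as well as its size.

Write $u=\sum u_iw^i$ and $\xi=\sum\xi_iw^i$, and let a prime denote $d/dw$. Following \cite{GOR}, define cycles $\mu_s\in\KK$ by
\begin{equation} \label{eq: mu}
\mu=\sum_s\mu_sw^{s-1}=2u'\xi-u\xi',\qquad\text{that is,}\qquad \mu_s=\sum_{i+j=s}(2i-j)\,u_i\xi_j .
\end{equation}
Give $u_i$ the degree $vz^i$ and $\xi_i$ the degree $bz^i$, written multiplicatively in three variables $v,b,z$. We abbreviate $(c)_p=(1-c)(1-cz)\cdots(1-cz^{p-1})$. The following presentation was conjectured in \cite{GOR}.

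\begin{theorem} \label{thm: koszul}
The graded commutative algebra $H_*(\KK)$ is generated by $u_0,u_1,\dots$ and $\mu_1,\mu_2,\dots$. Its defining relations are the coefficients of
\begin{equation} \label{eq: relations}
u^2=0,\qquad u\mu=0,\qquad u''\mu-u'\mu'=0,\qquad \mu\mu'=0.
\end{equation}
Its Hilbert series is
\[
F(v,b)=1+\sum_{p\ge1}v^pz^{p(p-1)}\,\frac{(-b)_{p-1}\,(1+bz^{2p-1})}{(z)_p}.
\]
\end{theorem}

The resulting lower bound holds only in homological degrees that are small compared with $n$. It suffices because of the form of the upper bound. By viewing $T(n,n\pm1)$ as cables of the unknot, we show that $k_n$ bounds the normalized Poincar\'e polynomial of $T(n,n+1)$ from above, and that the error can only increase with $n$. An error for one value of $n$ would thus persist, in the same bidegree, until it contradicted the lower bound.

\begin{remark}
We do not compute $\Kh(T(n,m))$ for $|m-n|\ge2$, or the torsion at primes $p\le n$. The upper bound uses the isotopy between $T(n,n-1)$ and $T(n-1,n)$, and it divides by $n!$.
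\end{remark}

\subsection*{Organization}

Section \ref{sec: prelim} collects the results that we quote. We prove the upper bound in Section \ref{sec: upper} and Theorem \ref{thm: koszul} in Section \ref{sec: koszul}. Section \ref{sec: splitting} derives the lower bound from the link splitting map. In Section \ref{sec: main} we compare the bounds to prove Theorem \ref{thm: main}, and in Section \ref{sec: applications} we deduce the corollaries.

\section{Preliminaries} \label{sec: prelim}

\subsection{Normalizations}

All inequalities between polynomials or power series are meant coefficientwise. For a link diagram $D$, let $\langle D\rangle$ be the Poincar\'e polynomial of the homology of the cube of resolutions, in which a resolution with $r$ one-smoothings is shifted by $(tq)^r$. If $D$ is oriented and has $n_\pm$ crossings of each sign, then $P_\F(D)=t^{-n_-}q^{n_+-2n_-}\langle D\rangle$.

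For a braid $\beta$ on $n$ strands with writhe $e$, put $\widetilde P_\F(\beta)=q^{n-e}P_\F(\hat\beta)$. Let $\gamma_n=\sigma_1\cdots\sigma_{n-1}$, so that $\gamma_n^m$ closes to $T(n,m)$, and let $\tau_n=\gamma_n^n$ be the full twist. Define
\begin{equation} \label{eq: Kn}
K_n=q^{-(n^2-n-1)}P_\F(T(n,n+1))=\widetilde P_\F(\gamma_n^{n+1})=\widetilde P_\F(\gamma_{n+1}^{n}).
\end{equation}
Sto\v{s}i\'c \cite{Stosic1} proved that for $2\le n<m$, the polynomials $\widetilde P_\Q(\gamma_n^m)$ and $\widetilde P_\Q(\gamma_n^{m-1})$ agree in homological degrees less than $n+m-3$. We need only the following consequence.

\begin{theorem}[\cite{Stosic1}] \label{thm: stability}
For $m>n\ge2$ and $\F=\Q$, the polynomials $\widetilde P_\Q(\gamma_n^m)$ and $K_n$ agree in homological degrees less than $n$.
\end{theorem}

\subsection{The annular cobordism category} \label{ssec: annular}

Let $\A$ be an annulus. Let $\BN(\A)$ be Bar-Natan's category \cite{BarNatan} of closed curves in $\A$ and dotted cobordisms in $\A\times[0,1]$, with coefficients in $\F$. The relations are the sphere, dotted sphere, two-dot, and neck-cutting relations. We adjoin grading shifts $q^j$, direct sums, and images of idempotents. Let $c^m$ denote $m$ parallel essential circles.

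The structure of this category is described in \cite{Russell, HRW}. An inessential circle is isomorphic to $q\emptyset\oplus q^{-1}\emptyset$. The morphisms from $c^m$ to $c^{m'}$ are spanned by products of $S^1$ with dotted Temperley--Lieb diagrams, where a closed undotted loop has value $2$. The undotted diagrams are exactly those of degree zero. If $n!$ is invertible in $\F$, then for $m\le n$ the Jones--Wenzl idempotent defines a summand $V_m$ of $c^m$, and
\begin{equation} \label{eq: decomposition}
c^m\cong\bigoplus_{0\le i\le m/2}V_{m-2i}^{\oplus\left(\binom mi-\binom m{i-1}\right)}.
\end{equation}
An undotted morphism $V_m\to V_{m'}$ is a scalar if $m=m'$, and is zero otherwise.

We use two linear functors on $\BN(\A)$. The first is the annular TQFT \cite{APS, GLW}. It assigns to an essential circle a space with basis $v_\pm$, of weight $\pm1$ and $q$-degree $0$. It assigns to an inessential circle a space with basis $1,X$, of weight $0$ and $q$-degrees $1,-1$. Merging two circles is a commutative product with unit $1$, in which
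\begin{equation} \label{eq: merge}
v_+v_-=X,\qquad v_\pm^2=Xv_\pm=X^2=0.
\end{equation}
A dot on an essential circle acts as zero. The object $V_m$ is sent to a space with one generator in each of the weights $m,m-2,\dots,-m$.

For the second functor, embed $\A$ in $\mathbb R^3$ as an unknotted band with one full twist, so that $c^n$ becomes the link $T(n,n)$. Given a curve $C\subset\A$, shade its complement in checkerboard fashion, leaving the inner boundary of $\A$ unshaded, and orient $C$ as the boundary of the shaded region. Orient cobordisms by the same rule. Then
\[
\FF(C)=\Kh(C;\F)
\]
defines a functor from $\BN(\A)$ to bigraded vector spaces; see \cite{HRW}. Here we use Blanchet's strictly functorial model \cite{Blanchet}. Its complexes are isomorphic over $\Z$ to Khovanov's, and under these isomorphisms the chain map of an oriented planar saddle agrees with Khovanov's up to sign \cite{BHPW}.

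\subsection{Rasmussen's spectral sequence} \label{ssec: rasmussen}

Let $R=\Q[x_1,\dots,x_n]$ with $\deg x_i=2$, and let $B_i=R\otimes_{R^{s_i}}R$. The Rouquier complex of $\sigma_i$ is the multiplication map $B_i\to R$, with $R$ in cohomological degree $0$. The Rouquier complex of a positive braid $\beta$ is the tensor product of these complexes. Let $C(\beta)$ be the result of applying Hochschild cohomology $\HH^*(R,-)$ to each of its terms.

The polynomial $f=\frac13\sum x_i^3$ acts in the same way on both sides of any Soergel bimodule $B$. On a projective bimodule resolution of $R$, the map $f\otimes1-1\otimes f$ has a null-homotopy, which is unique up to homotopy. Precomposition with it gives an operator
\[
d_-\colon \HH^j(R,B)\to\HH^{j-1}(R,B),
\]
which is natural in $B$ and independent of the resolution. The Koszul resolution gives the usual formula $d_-=\frac13\sum(x_i^2+x_ix_i'+x_i'^2)\,\partial/\partial\theta_i$, where $x_i'$ denotes the right action. In particular,
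\begin{equation} \label{eq: unlink}
d_-=\sum x_i^2\,\partial/\partial\theta_i\quad\text{on}\quad\HH^*(R,R)=R\otimes\Lambda[\theta_1,\dots,\theta_n].
\end{equation}

Thus $C(\beta)$ is a double complex. To an element of internal degree $m$ in $\HH^j$ of the term of cohomological degree $-i$, we assign the bidegree $t^{i+j}q^{m+6j}$. Then $x_i$ has bidegree $q^2$, $\theta_i$ has bidegree $tq^4$, and both differentials have bidegree $t^{-1}$.

Rasmussen \cite{Rasmussen} showed that the total homology of this double complex is the $\mathfrak{sl}_2$ Khovanov--Rozansky homology of $\hat\beta$; see also \cite{BGHW} for the formulation with Soergel bimodules. That homology is dual to $\Kh(\hat\beta;\Q)$ \cite{KR, Hughes}. In our normalization, the element $1\in R$ has bidegree $t^0q^0$ and is dual to the generator of lowest degree in the oriented resolution. The statement is then as follows.

\begin{theorem}[\cite{Rasmussen}] \label{thm: rasmussen}
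For a positive braid $\beta$, the total homology of $C(\beta)$ has Poincar\'e polynomial $\widetilde P_\Q(\beta)$.
\end{theorem}

Filtering by Hochschild degree gives a spectral sequence $E_r(\beta)$ converging to this homology. The page $E_1(\beta)$ is the triply graded homology of $\hat\beta$, the differential $d_1$ is induced by $d_-$, and $d_r$ lowers the Hochschild degree by $r$. In particular, $E_{n+1}=E_\infty$.

\section{An upper bound from the annulus} \label{sec: upper}

In this section, we bound $K_n$ from above. We assume throughout that $n\ge2$ and that $n!$ is invertible in $\F$.

Let $C_n^\pm$ be the cube of resolutions of the closure of $\gamma_n^{\pm1}$, regarded as a complex over $\BN(\A)$. We shift it so that the braid-like resolution $c^n$ lies in bidegree $t^0q^0$. Versions of the next lemma appear in \cite{GLW, GorskyWedrich}; we give a proof that works over $\F$.

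\begin{lemma} \label{lemma: coxeter}
There are homotopy equivalences
\[
C_n^+\simeq\bigl(V_n\to q^2V_{n-2}\bigr),\qquad C_n^-\simeq\bigl(q^{-2}V_{n-2}\to V_n\bigr),
\]
where $V_n$ lies in homological degree $0$.
\end{lemma}

\begin{proof}
We first compute the homology of $C_n^+$ under the annular TQFT. In any resolution, the one-smoothings join the $n$ strands into consecutive blocks. A block of $m$ strands closes to a single circle, which is essential exactly when $m$ is odd. Each edge of the cube merges two adjacent blocks.

Consider the commutative algebra
\[
B=\F[e,v_+,v_-]/(v_+^2,v_-^2),\qquad |e|=2,\quad |v_\pm|=1.
\]
Identify the space assigned to a block of $m$ strands with the degree $m$ part of $B$, as follows. For $m=2i+1$, send $v_\pm$ to $e^iv_\pm$. For $m=2i$, send $1$ to $e^i$ and $X$ to $e^{i-1}v_+v_-$. By \eqref{eq: merge}, merging blocks is multiplication in $B$. The cube is therefore the degree $n$ part of the reduced bar complex of $B$, with bar length $l$ placed in homological degree $n-l$.

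By the K\"unneth theorem, $\Tor^B(\F,\F)$ has one generator for each triple $(\epsilon,i,j)$ with $\epsilon\in\{0,1\}$ and $i,j\ge0$. It is represented by a signed sum of words with $\epsilon$ letters $e$, $i$ letters $v_+$, and $j$ letters $v_-$. When $2\epsilon+i+j=n$, this generator has homological degree $\epsilon$, $q$-degree $2\epsilon$, and weight $i-j$. So the homology has the weights of $V_n$ in bidegree $t^0q^0$, the weights of $V_{n-2}$ in bidegree $tq^2$, and nothing else.

Now write each term of $C_n^+$ as a sum of objects $q^jV_m$ with $m\le n$. Use Gaussian elimination to cancel components of the differential that are nonzero scalars, until none remain. Every remaining component is a combination of dotted diagrams, so the annular TQFT sends it to zero. The remaining objects can therefore be read off from the homology just computed. This proves the first equivalence. The second follows by turning all cobordisms upside down.
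\end{proof}

For $0\le m\le n$, put $e_m=\lfloor m^2/2\rfloor$ and $\lambda_m=t^{e_m}q^{3e_m-m^2+2m}$. Let $A_m$ be $\lambda_m$ times the Poincar\'e polynomial of $\FF(V_m)$. Then $A_0=1$ and $A_1=K_1=1+q^2$, and
\begin{equation} \label{eq: lambda}
\lambda_n/\lambda_{n-2i}=t^{2i(n-i)}q^{2i(n-i+2)}.
\end{equation}

\begin{proposition} \label{prop: inequalities}
We have
\begin{gather}
\label{eq: Tnn}
\widetilde P_\F(\tau_n)=\sum_{0\le i\le n/2}\left(\binom ni-\binom n{i-1}\right)t^{2i(n-i)}q^{2i(n-i+2)}A_{n-2i},\\
\label{eq: inequalities}
A_n\le K_{n-1}+t^{2n-2}q^{2n}A_{n-2},\qquad K_n\le A_n+t^{2n-1}q^{2n+4}A_{n-2}.
\end{gather}
\end{proposition}

\begin{proof}
Let $C$ be a resolution of the closure of $\gamma_n^{\pm1}$, and let $D_C$ be the diagram obtained by inserting the full twist $\tau_n$. This is a diagram of $C$ as it lies on the twisted band. With the checkerboard orientation, the $n$ strands of the full twist alternate in direction. Hence $e_n$ of its $n(n-1)$ crossings are negative, whatever $C$ is. It follows that $q^n\langle D_C\rangle$ is $\lambda_n$ times the Poincar\'e polynomial of $\FF(C)$. Taking $C=c^n$ and using \eqref{eq: decomposition} and \eqref{eq: lambda}, we obtain \eqref{eq: Tnn}.

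Next, filter the Khovanov complex of the closure of $\tau_n\gamma_n^{\pm1}$ by the number of one-smoothings among the last $n-1$ crossings. The $E_1$ page of the resulting spectral sequence is a cube whose vertices are shifts of the spaces $\FF(C)$ and whose edges are Khovanov's saddle maps. On each edge, the map used by $\FF$ differs from Khovanov's by a sign. In both models, the chain maps of two disjoint saddles commute, and their composite is nonzero over $\Z$. These signs therefore form a $1$-cocycle on the cube, and we may remove them by changing signs at vertices. So the $E_1$ page is the complex $\FF(C_n^\pm)$, up to a shift.

By Lemma \ref{lemma: coxeter}, the $E_2$ page lies in two adjacent columns, so the spectral sequence collapses there. Thus $\widetilde P_\F(\tau_n\gamma_n^{\pm1})$ is $\lambda_n$ times the Poincar\'e polynomial of the homology of $\FF(C_n^\pm)$. By \eqref{eq: Kn}, it equals $K_n$ for the upper sign and $K_{n-1}$ for the lower sign.

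For the upper sign, the homology is no larger than $\FF(V_n)\oplus tq^2\FF(V_{n-2})$. For the lower sign, it contains the cokernel of a map $q^{-2}\FF(V_{n-2})\to\FF(V_n)$. Since $\lambda_n/\lambda_{n-2}=t^{2n-2}q^{2n+2}$, these two statements give \eqref{eq: inequalities}.
\end{proof}

\begin{corollary} \label{cor: monotone}
There is a chain of inequalities
\[
0=k_1-K_1\le a_2-A_2\le k_2-K_2\le\dots\le a_n-A_n\le k_n-K_n.
\]
\end{corollary}

\begin{proof}
For $2\le m\le n$, subtracting \eqref{eq: inequalities} from \eqref{eq: recursion} gives
\begin{align*}
a_m-A_m&\ge(k_{m-1}-K_{m-1})+t^{2m-2}q^{2m}(a_{m-2}-A_{m-2}),\\
k_m-K_m&\ge(a_m-A_m)+t^{2m-1}q^{2m+4}(a_{m-2}-A_{m-2}).
\end{align*}
We have $a_0=A_0$ and $a_1=A_1$, so the last term in each line is nonnegative by induction.
\end{proof}

\section{The homology of the Koszul model} \label{sec: koszul}

In this section, we prove Theorem \ref{thm: koszul}. We work over $\Q$. The main device is a shift of indices, which was used in \cite{CLM, BGK} to derive Rogers--Ramanujan recursions for the ring
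\[
W=\Q[u_0,u_1,\dots]/(\text{coefficients of }u^2)
\]
and its truncations. To extend it to the odd generators, we allow the series $\xi$ to have a pole.

The shift $S$ replaces $u_i,\xi_i,\mu_i$ by $u_{i+1},\xi_{i+2},\mu_{i+3}$. On Hilbert series, it substitutes $(vz,bz^2)$ for $(v,b)$. If $u=w\tilde u$ and $\xi=w^2\tilde\xi$, then \eqref{eq: mu} gives $\mu=w^3\tilde\mu$, so $S$ is compatible with the definition of $\mu$. The relations \eqref{eq: relations} for $(u,\mu)$ are equivalent to those for $(\tilde u,\tilde\mu)$. This is clear except for the third, where
\[
u''\mu-u'\mu'=w^4(\tilde u''\tilde\mu-\tilde u'\tilde\mu')-w^3(\tilde u\tilde\mu)'-3w^2\tilde u\tilde\mu .
\]

We have $W/(u_0)=SW$ and $W/(u_0,u_1)=S^2W$. The monomials $u_{i_1}\cdots u_{i_p}$ with $i_{l+1}-i_l\ge2$ form a basis of $W$ \cite{FS, BMS}. Since $u_0^2=u_0u_1=0$ in $W$, it follows that
\begin{equation} \label{eq: ann}
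\text{multiplication by $u_0$ induces an injection }W/(u_0,u_1)\to W.
\end{equation}

\subsection{Two families of algebras}

For $m\ge0$, let $\PP_m$ be the graded commutative algebra with even generators $u_i$ $(i\ge0)$, odd generators $\mu_s$ $(s\ge-m)$ of degree $vbz^s$, and relations \eqref{eq: relations}. Explicitly, the last three relations say that for each $N$,
\begin{equation} \label{eq: modes}
\sum_{i+s=N}u_i\mu_s=0,\qquad \sum_{i+s=N}i(i-s)\,u_i\mu_s=0,\qquad \sum_{\substack{r+s=N\\ r<s}}(s-r)\,\mu_r\mu_s=0 .
\end{equation}
The algebra presented in Theorem \ref{thm: koszul} is $\PP=\PP_0/(\mu_0)$.

Let $\QQ_m$ be the subalgebra of $W\otimes\Lambda[\xi_j: j\ge-m]$ generated by the $u_i$ and the elements $\mu_s$ of \eqref{eq: mu}, where now $\xi=\sum_{j\ge-m}\xi_jw^j$. The lowest of these elements is
\begin{equation} \label{eq: lowest}
\mu_{-m}=m\,u_0\xi_{-m}.
\end{equation}
Expanding \eqref{eq: mu} gives the identities
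\begin{equation} \label{eq: identities}
\begin{aligned}
u\mu&=(u^2)'\xi-u^2\xi',\\
2(u''\mu-u'\mu')&=(u^2)'\xi''-(u^2)''\xi',\\
\mu\mu'&=u^2\xi'\xi''-(u^2)'\xi\xi''+(u^2)''\xi\xi'.
\end{aligned}
\end{equation}
Hence there are surjections $\PP_m\to\QQ_m$ and $\PP\to\QQ_0$.

Define
\[
G(v,c)=\sum_{p\ge0}v^pz^{p(p-1)}\frac{(-c)_p}{(z)_p}.
\]
Comparing coefficients of $v^p$ shows that
\begin{align}
\label{eq: G} G(v,c)&=G(vz,c)+v(1+c)\,G(vz^2,cz),\\
\label{eq: F} F(v,b)&=G(vz,b)+v\,G(vz^2,b).
\end{align}

\begin{lemma} \label{lemma: poles}
For $m\ge1$, both $\PP_m$ and $\QQ_m$ have Hilbert series $G(v,bz^{-m})$.
\end{lemma}

\begin{proof}
Write the two Hilbert series as $P_m(v,c)$ and $Q_m(v,c)$, where $c=bz^{-m}$. These are power series in $v$, $c$, and $z$, and they equal $1$ at $v=0$.

We first bound $P_m$ from above. Let $\nu=\mu_{-m}$. We have $\PP_m/(u_0,\nu)=S\PP_{m+2}$ and $\PP_m/I=S^2\PP_{m+3}$, where
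\[
I=(u_0,\,u_1,\,\nu,\,\mu_{1-m},\,\mu_{2-m}).
\]
The first two relations of \eqref{eq: modes}, for $N=-m$ and $N=1-m$, give $u_0\nu=u_1\nu=u_0\mu_{1-m}=0$. The third, for $N=1-2m$ and $N=2-2m$, gives $\nu\mu_{1-m}=\nu\mu_{2-m}=0$. Thus $\nu I=0$. For $N=2-m$, the first two relations read
\[
u_0\mu_{2-m}+u_1\mu_{1-m}+u_2\nu=0,\qquad m\,u_1\mu_{1-m}+2(m+2)\,u_2\nu=0.
\]
As $m\ne0$, the element $u_0\mu_{2-m}$ is a multiple of $\nu$. Thus $u_0I\subset(\nu)$. The cyclic modules $(\nu)$ and $(u_0,\nu)/(\nu)$ are therefore quotients of $\PP_m/I$, generated in degrees $vc$ and $v$. This gives
\[
P_m(v,c)\le P_{m+2}(vz,c)+v(1+c)\,P_{m+3}(vz^2,cz).
\]

We next bound $Q_m$ from below. Setting $u_0=0$ in $W$ maps $\QQ_m$ onto $S\QQ_{m+2}$. By \eqref{eq: lowest}, the kernel contains $u_0(\QQ_m+\xi_{-m}\QQ_m)$. The space $\QQ_m+\xi_{-m}\QQ_m$ is the algebra generated by $\QQ_m$ and $\xi_{-m}$, which is $\Lambda[\xi_{-m}]\otimes\QQ_{m-1}$. By \eqref{eq: ann}, its product with $u_0$ is isomorphic to its image modulo $(u_0,u_1)$. That image is $\Lambda[\xi_{-m}]\otimes S^2\QQ_{m+3}$. Hence
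\[
Q_m(v,c)\ge Q_{m+2}(vz,c)+v(1+c)\,Q_{m+3}(vz^2,cz).
\]

Compare both inequalities with \eqref{eq: G}, and induct on the sum of the exponents of $v$ and $z$, for all $m\ge1$ at once. We obtain $P_m\le G\le Q_m$. Since $\PP_m$ surjects onto $\QQ_m$, equality holds.
\end{proof}

\begin{lemma} \label{lemma: nopole}
The natural maps
\[
\PP\to W\otimes\Lambda[\xi_0,\xi_1,\dots]\qquad\text{and}\qquad \PP/u_0\PP\to (W/(u_0))\otimes\Lambda[\xi_0,\xi_1,\dots]
\]
are injective. The Hilbert series of $\PP/u_0\PP$, $u_0\PP$, and $\PP$ are $G(vz,b)$, $vG(vz^2,b)$, and $F(v,b)$, respectively.
\end{lemma}

\begin{proof}
The second map is the surjection of $\PP/u_0\PP=S\PP_2$ onto $S\QQ_2$. By Lemma \ref{lemma: poles}, it is injective and its source has Hilbert series $G(vz,b)$.

In $\PP$, the element $u_0$ is annihilated by $u_0$, $u_1$, and $\mu_1$. So $u_0\PP$ is a quotient of $S^2\PP_4$, generated in degree $v$. It surjects onto $u_0\QQ_0$, which is isomorphic to $S^2\QQ_4$ by \eqref{eq: ann}. By Lemma \ref{lemma: poles}, the map $u_0\PP\to u_0\QQ_0$ is an isomorphism, and both sides have Hilbert series $vG(vz^2,b)$. The first map is thus injective on $u_0\PP$ and on the quotient by it. The Hilbert series of $\PP$ follows from \eqref{eq: F}.
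\end{proof}

\subsection{Generation}

It remains to show that $\KK$ has no further homology.

\begin{proof}[Proof of Theorem \ref{thm: koszul}]
Write $H=H_*(\KK)$. The right sides of \eqref{eq: identities} are $-d(\xi\xi')$, $d(\xi'\xi'')$, and $d(\xi\xi'\xi'')$, so there is an algebra map $\PP\to H$. The projection $\KK\to W\otimes\Lambda[\xi_0,\xi_1,\dots]$ kills boundaries, and so it induces a map on $H$. Lemma \ref{lemma: nopole} then shows that $\PP\to H$ and $\PP/u_0\PP\to H/u_0H$ are injective.

We have $\KK/u_0\KK=S\KK\otimes\Lambda[\xi_0,\xi_1]$, with $d\xi_0=d\xi_1=0$. Since multiplication by $u_0$ is injective on $\KK$, there is an exact sequence
\begin{equation} \label{eq: les}
0\to H/u_0H\to SH\otimes\Lambda[\xi_0,\xi_1]\to\Ann_H(u_0)\to0.
\end{equation}
The differential has degree $v^2/b$, so the second map has degree $v/b$. We claim that the Hilbert series of $\PP$ satisfy the corresponding identity:
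\begin{equation} \label{eq: count}
(1+b)(1+bz)\,F(vz,bz^2)=G(vz,b)+\frac bv\bigl(F(v,b)-G(vz^2,b)\bigr).
\end{equation}
By \eqref{eq: G} and \eqref{eq: F}, the right side equals $G(vz,b)+bG(vz^2,b)+bz(1+b)G(vz^3,bz)$. The coefficient of $v^p$ on each side is then $z^{p^2}(-b)_{p+1}(1+bz^{2p+1})/(z)_p$, which proves the claim. By Lemma \ref{lemma: nopole}, the two terms on the right of \eqref{eq: count} are the Hilbert series of $\PP/u_0\PP$ and $b/v$ times that of $\Ann_\PP(u_0)$.

We now prove that $\PP=H$ in each degree $v^pb^jz^s$, by induction on $p+2j+s$. The case $p=j=0$ is trivial. Otherwise, the middle term of \eqref{eq: les} in this degree involves only parts of $H$ covered by the inductive hypothesis, because $S$ raises $p+2j+s$ by $p+2j$. Its dimension is therefore given by \eqref{eq: count}. The outer terms of \eqref{eq: les} contain $\PP/u_0\PP$ and $\Ann_\PP(u_0)$, whose dimensions already add up to this number. Hence $H=\PP+u_0H$ in the given degree. Finally, $u_0H\subset\PP$ in this degree by the inductive hypothesis.
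\end{proof}

\section{The link splitting map} \label{sec: splitting}

In this section, we use Theorem \ref{thm: koszul} to bound $K_n$ from below. We fix $n\ge2$, write $\tau=\tau_n$, and continue to work over $\Q$.

\subsection{Crossing changes}

We recall the deformation from \cite{GH}. Give the strands of a pure braid $\beta$ formal weights $y_1,\dots,y_n$, each of bidegree $t^{-2}q^{-2}$. Let $m\colon B_i\to R$ be multiplication, and let $m^*\colon R\to B_i$ send $1$ to $x_i-x'_{i+1}$. At a crossing where the weights differ by $y$, one uses the curved complex on $B_i\oplus R$ with maps $(m,\,ym^*)$ if the crossing is positive, and $(ym,\,m^*)$ if it is negative. After tensoring these together and applying $\HH^*$, the curvature vanishes. The resulting homology is denoted $\HY(\beta)$. Setting the weights to zero gives a map $\HY(\beta)\to E_1(\beta)$.

The crossing change map from a positive crossing to a negative one is the identity on $B_i$ and multiplication by $y$ on $R$. It is the counterpart of the map in \cite[Section 6]{GujralLevine}. Changing half of the crossings of $\tau^k$ produces the trivial braid, and so gives a \emph{link splitting map}
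\[
\Psi\colon\HY(\tau^k)\to\Q[x,y,\theta]:=\Q[x_1,\dots,x_n,y_1,\dots,y_n]\otimes\Lambda[\theta_1,\dots,\theta_n].
\]
Each pair of strands is involved in $k$ crossing changes. Hence $\Psi$ sends the class of $1\in R$ to a nonzero multiple of $\Delta^k$, where $\Delta=\prod_{i<j}(y_i-y_j)$, and $\Delta^{-k}\Psi$ preserves bidegrees.

Let $\JJ\subset\Q[x,y,\theta]$ be the ideal generated by the elements that are antisymmetric under simultaneous permutation of the three sets of variables.

\begin{theorem}[\cite{GH}] \label{thm: GH}
For $k\ge0$, the map $\Psi$ is an isomorphism from $\HY(\tau^k)$ onto $\JJ^k$. Setting the weights to zero identifies $E_1(\tau^k)$ with $\JJ^k/(y_1,\dots,y_n)\JJ^k$. Under these identifications, the products $\HY(\tau^k)\otimes\HY(\tau^l)\to\HY(\tau^{k+l})$ and $E_1(\tau^k)\otimes E_1(\tau^l)\to E_1(\tau^{k+l})$ are given by multiplication of polynomials.
\end{theorem}

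These products come from the cup product $\HH^*(R,B)\otimes\HH^*(R,B')\to\HH^*(R,B\otimes_RB')$. We need them on the later pages as well.

\begin{lemma} \label{lemma: leibniz}
For every $r\ge1$, the cup product makes $\bigoplus_kE_r(\tau^k)$ a graded commutative algebra on which $d_r$ is a derivation.
\end{lemma}

\begin{proof}
Compute $d_-$ with the bar resolution, using the null-homotopy that inserts $f$ in every position. On cochains, this gives
\[
(d_-\phi)(r_1,\dots,r_{j-1})=\sum_{i=0}^{j-1}(-1)^i\phi(r_1,\dots,r_i,f,r_{i+1},\dots,r_{j-1}),
\]
which satisfies the Leibniz rule for the cup product. The Rouquier differential also satisfies it, by naturality of the cup product. So $C(\tau^k)\otimes C(\tau^l)\to C(\tau^{k+l})$ is a map of double complexes, and it induces a pairing of spectral sequences. The product is associative and graded commutative on $E_1$ by Theorem \ref{thm: GH}, and hence on all later pages.
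\end{proof}

\subsection{The limiting spectral sequence}

The element $\Delta\in\JJ$ defines a class in $E_1(\tau)$ of bidegree $t^0q^0$. It has Hochschild degree zero, so it is a cycle on every page. Let $E_r$ be the direct limit of the spaces $E_r(\tau^k)$ under multiplication by this class. Direct limits are exact, so by Lemma \ref{lemma: leibniz} the $E_r$ form a spectral sequence of algebras.

The first differential was determined in \cite{BGHW}. We repeat the computation in order to keep track of the product.

\begin{proposition} \label{prop: E1}
As a differential graded algebra, $(E_1,d_1)$ is isomorphic to $\KK_n$. The Hochschild degree counts the factors $\xi_i$, and the bidegree is given by
\begin{equation} \label{eq: specialize}
v=q^2,\qquad b=tq^4,\qquad z=t^2q^2.
\end{equation}
\end{proposition}

\begin{proof}
By Theorem \ref{thm: GH}, we have $E_1=M/(y_1,\dots,y_n)M$, where
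\[
M=\bigcup_k\Delta^{-k}\JJ^k\subset\Q[x,y,\theta][\Delta^{-1}].
\]
Let $u(w)=\sum_{i<n}u_iw^i$ and $\xi(w)=\sum_{i<n}\xi_iw^i$ be the interpolating polynomials with $u(y_j)=x_j$ and $\xi(y_j)=\theta_j$. Their coefficients are symmetric and have the stated degrees. Since the Vandermonde matrix is invertible, they freely generate a graded commutative algebra $M'$ over $\Q[y_1,\dots,y_n]$.

By Cramer's rule, $\Delta u_i$ and $\Delta\xi_i$ are antisymmetric polynomials, so $M'\subset M$. Conversely, $M'$ contains $\Q[x,y,\theta]$. If we write an antisymmetric polynomial in terms of the $u_i$ and $\xi_i$, its coefficients are antisymmetric polynomials in the weights, and are thus divisible by $\Delta$. So $\Delta^{-1}\JJ\subset M'$, and $M=M'$.

The operator $d_-$ is natural in the bimodule. It therefore acts on $\HY(\tau^k)$, linearly over the weights, and commutes with $\Psi$. So we may compute it on the unlink, where \eqref{eq: unlink} gives
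\[
d_-u_i=0,\qquad d_-\xi(y_j)=x_j^2=u(y_j)^2.
\]
Thus $d_-\xi(w)$ is the remainder of $u(w)^2$ on division by $\prod_j(w-y_j)$. When the weights are set to zero, this becomes $u(w)^2$ modulo $w^n$.
\end{proof}

Let $F_\infty(q,t)$ be the series obtained from $F(v,b)$ by the substitution \eqref{eq: specialize}.

\begin{proposition} \label{prop: lower}
For $\F=\Q$, we have $K_n\ge F_\infty$ in homological degrees less than $n$.
\end{proposition}

\begin{proof}
An element of $\KK$ of homological degree less than $2n$ has $z$-degree less than $n$. The differential preserves the $z$-degree, and $\KK_n$ coincides with $\KK$ in $z$-degrees less than $n$. By Proposition \ref{prop: E1} and Theorem \ref{thm: koszul}, the part of $E_2$ in homological degrees less than $2n$ has the dimensions given by $F_\infty$. It is spanned by products of the classes $u_i$ and $\mu_i$ with $i<n$.

These classes have Hochschild degree $0$ or $1$, so $d_r$ vanishes on them for every $r\ge2$. By the Leibniz rule, it vanishes on their products. So no differential $d_r$ with $r\ge2$ starts in homological degree less than $2n$. Each $d_r$ lowers the homological degree by one, and hence $E_\infty=E_2$ in homological degrees less than $n$.

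Finally, $E_\infty$ is the direct limit of the spaces $E_\infty(\tau^k)$. For $k\ge2$, their dimensions in homological degrees less than $n$ are the coefficients of $K_n$, by Theorems \ref{thm: rasmussen} and \ref{thm: stability}. A direct limit of vector spaces of dimension $N$ has dimension at most $N$, which gives the inequality.
\end{proof}

\section{Comparing the bounds} \label{sec: main}

We can now prove Theorem \ref{thm: main}. The last step is to identify the limit of the polynomials $k_n$.

\begin{definition} \label{def: admissible}
An \emph{admissible sequence} is a possibly empty sequence of integers $0\le i_1<\dots<i_p$, some of which are marked, subject to the following conditions:
\begin{enumerate}
\item no marked entry is zero;
\item $i_{l+1}-i_l\ge2$ for all $l$, and $i_{l+1}-i_l\ge3$ if $i_l$ is marked.
\end{enumerate}
Its \emph{monomial} is the product of $vz^i$ over the unmarked entries $i$ and $vbz^i$ over the marked entries $i$, with $v,b,z$ as in \eqref{eq: specialize}.
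\end{definition}

\begin{lemma} \label{lemma: sequences}
The polynomial $k_n$, for $n\ge1$, is the sum of the monomials of the admissible sequences with all entries less than $n$. The sum over all admissible sequences is $F_\infty$. In particular, $k_n\le F_\infty$.
\end{lemma}

\begin{proof}
We show at the same time that $a_n$ is the sum over the sequences with entries less than $n$ that do not end in a marked $n-1$. Both statements hold for the initial values $a_0$, $a_1$, and $k_1$. For $n\ge2$, the sequences that may precede a final entry $n-1$ are exactly those counted by $a_{n-2}$. That entry contributes $t^{2n-2}q^{2n}$ if it is unmarked, and $t^{2n-1}q^{2n+4}$ if it is marked. This gives the recursion \eqref{eq: recursion}.

Now fix $p\ge1$ and the set of marked positions. Every admissible sequence of this type is obtained uniquely from the smallest one by adding a partition with at most $p$ parts, which gives a factor $1/(z)_p$. With no marks, the smallest sequence is $0,2,\dots,2p-2$, with monomial $v^pz^{p(p-1)}$. Marking position $l$ raises the $p-l$ later entries by one. If $l=1$, it also raises all $p$ entries by one more. Summing over the sets of marked positions therefore gives the factor
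\[
(1+bz^{2p-1})\prod_{l=2}^p(1+bz^{p-l})=(1+bz^{2p-1})\,(-b)_{p-1}.
\]
The total is the $p$th term of $F(v,b)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
The case $n=1$ is the unknot, so let $n\ge2$. Suppose first that $\F=\Q$. Fix a bidegree $t^hq^j$, and choose $N>\max(h,n)$. In this bidegree, Proposition \ref{prop: lower} and Lemma \ref{lemma: sequences} give
\[
K_N\ge F_\infty\ge k_N.
\]
Apply Corollary \ref{cor: monotone} with $N$ in place of $n$. Every term of the chain must vanish in this bidegree. As the bidegree was arbitrary, $K_m=k_m$ and $A_m=a_m$ for all $1\le m\le n$. Together with \eqref{eq: Kn} and \eqref{eq: Tnn}, this proves both formulas over $\Q$, and hence in characteristic zero.

Now suppose that $\F$ has characteristic greater than $n$. Corollary \ref{cor: monotone} and \eqref{eq: Tnn} hold over $\F$, so the two formulas are upper bounds for $P_\F$. They are also lower bounds, because $P_\F\ge P_\Q$ by the universal coefficient theorem.
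\end{proof}

To derive \eqref{eq: ST}, write $\alpha_n=t^{2n-2}q^{2n}$ and $b=tq^4$. By \eqref{eq: recursion}, we have $k_n=k_{n-1}+\alpha_n(1+b)a_{n-2}$. For $m\ge2$, it also gives $k_m-a_m=b(a_m-k_{m-1})$, and this identity is trivially true for $m=1$. Hence $(1+b)a_m=k_m+bk_{m-1}$ for all $m\ge1$. Taking $m=n-2$ yields the recursion of Shumakovitch and Turner.

\section{Applications to torsion, rank, and width} \label{sec: applications}

We finish with the two corollaries stated in the introduction.

\begin{proof}[Proof of Corollary \ref{cor: torsion}]
Let $L$ be one of the two links, and let $p>n$. If $\Kh(L;\Z)$ had $p$-torsion, then $\Kh(L;\F_p)$ would have larger total dimension than $\Kh(L;\Q)$. By Theorem \ref{thm: main}, the two dimensions are equal.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: size}]
The statement about dimensions is \eqref{eq: ST} at $q=t=1$.

For the width, we use Lemma \ref{lemma: sequences}. An entry $i$ of an admissible sequence contributes $2-2i$ to $\delta$ if it is unmarked, and $4-2i$ if it is marked. Only the first entry can contribute a positive amount, and that amount is at most $2$. So the largest value of $\delta$ in $k_n$ is $2$, attained by the sequence $(0)$. Counted from the top, the entries are at most $n-1,n-3,\dots$. The smallest value is therefore attained by taking all the positive numbers in this list, unmarked. It equals
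\[
-2\bigl((n-2)+(n-4)+\cdots\bigr)=-2\lfloor (n-1)^2/4\rfloor,
\]
where the sum runs over the nonnegative terms. The width is thus $\lfloor (n-1)^2/4\rfloor+2$.
\end{proof}

\end{document}
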